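\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ep}{\varepsilon}

\title{Rigidity in central extensions of certain lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a torsion-free group acting simply transitively on the vertices of a product of two regular trees. Under a non-degeneracy condition, which holds for the quaternionic lattices of Mozes, we will show that every central extension of $\Gamma$ by $\Z$ with non-torsion class has property (T) relative to $\Z$. Hence the Haagerup property does not pass to central extensions. The same method yields property $(\tau)$ for irreducible cocompact lattices in products of semisimple Lie groups.
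\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group. It has the Haagerup property if it acts properly by isometries on a Hilbert space. It has property (T) relative to a subgroup $\Lambda$ if every unitary representation of $\Gamma$ with almost invariant vectors has a non-zero $\Lambda$-fixed vector. For infinite $\Lambda$, the two properties exclude each other. This paper deals with the following question from \cite[Chapter 7]{CCJJV}: does a central extension of a group with the Haagerup property have the Haagerup property? We will show that the answer is negative, even for an extension by $\Z$ of a group acting freely and cocompactly on a product of two trees.

The Haagerup property passes to extensions with amenable quotient, while $\Z^2\rtimes\SL_2(\Z)$ shows that an abelian kernel can destroy it. For connected Lie groups, the classification in \cite[Chapter 4]{CCJJV} shows that a central kernel cannot. Property (T) relative to an infinite central subgroup is known to arise from a theorem of Serre \cite[Section 1.7]{BHV}, and Nicoara, Popa and Sasyk \cite{NPS} proved a relative version in terms of projective representations. These arguments start from rigidity of the quotient, which is not available to us. Irreducible lattices in products do have weaker forms of rigidity. Shalom \cite{S} proved superrigidity for their reduced first cohomology, and Dogon and Vigdorovich \cite{DV} studied their central extensions by means of a spectral gap for finite dimensional representations. Also related is the recent discovery that $C^*(F_2\times F_2)$ fails the local lifting property \cite{I,MY,R}. What we need is a spectral gap for projective representations of arbitrary dimension which remains uniform as the cocycle tends to the trivial one.

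Our setting resembles a construction of Matui \cite{Ma}. He twisted a product of two Cantor $\Z$-systems by a finite abelian group $G$, or equivalently, divided a product of two $G$-extensions by a diagonal action of $G$. The twist is non-degenerate when each of the two directions alone generates $G$. He analysed classes of degree two by comparing a horizontal part with a vertical part, and used non-degeneracy to force the resulting functions on $G$ to be constant modulo $\Z$. This revealed torsion which the product does not have. We also compare two directions, although no theorem of \cite{Ma} is needed. Here the two systems are the geodesic flows of two trees, the group is a lattice $\Gamma$, and non-degeneracy is required in a uniform form. The quotient is a Cantor $\Z^2$-system introduced by Mozes \cite{Mo}. On it, the inner product of a horizontal function and a vertical function looks constant from the middle of a large square, up to an exponentially small error (Theorem \ref{corner}). Two devices are borrowed. One is the four-cycle estimate for quasi-random graphs \cite{CGW}. The other, familiar from the work of Lafforgue \cite{La}, is to absorb a small exponential loss in a fixed exponential gain.

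Relative property (T) is proved in Section 3, and Section 4 gives an explicit finitely presented example. In Section 5, which is not needed for the example, we apply the same comparison to ordinary representations of irreducible cocompact lattices in products of semisimple Lie groups, and deduce property $(\tau)$. This property is known when one factor has property (T) \cite{LZ}, and for the family of congruence subgroups \cite{C}. We are not aware of an earlier proof which covers all subgroups of finite index in, say, a cocompact irreducible lattice of $\SL_2(\R)\times\SL_2(\R)$.

\section{Mixing of a certain Cantor $\Z^2$-system}

Let $X$ and $Y$ be regular trees of degrees $p+1$ and $q+1$, where $p,q\geq2$. Let $\Gamma\subset\Aut(X)\times\Aut(Y)$ be a torsion-free group which acts simply transitively on the vertices of $X\times Y$. We call the $X$-direction horizontal and the $Y$-direction vertical. Fix a vertex $o=(o_X,o_Y)$. Let $A$ (resp.\ $B$) be the set of elements of $\Gamma$ which move $o$ to a horizontal (resp.\ vertical) neighbour. These sets are symmetric, and the $1$-skeleton of $X\times Y$ is the Cayley graph of $\Gamma$ for $A\cup B$.

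The elements of $A$ fix $o_Y$, and so they permute the sphere $S_n(Y)$ of radius $n$ around $o_Y$. Likewise $B$ permutes the sphere $S_n(X)$ around $o_X$. We call $\Gamma$ \emph{uniformly non-degenerate} if there is $\mu<1$ such that, for every $n$, the operators
\[ \frac{1}{p+1}\sum_{a\in A}a\ \text{ on }\ell^2(S_n(Y)),\qquad
\frac{1}{q+1}\sum_{b\in B}b\ \text{ on }\ell^2(S_n(X)) \]
have norm at most $\mu$ on the functions of mean zero. We assume this throughout Sections 2 and 3. In this section, $C$ denotes constants depending only on $\Gamma$.

A geodesic in $X$ is a sequence $x=(x_i)_{i\in\Z}$ of successively adjacent vertices with $x_{i-1}\neq x_{i+1}$. Let $\Omega$ be the set of $\Gamma$-orbits of pairs $(x,y)$ of geodesics in $X$ and $Y$. It is a Cantor set, on which the two shifts generate a $\Z^2$-action. By a function on $\Omega$ we always mean a $\Gamma$-invariant function of finitely many of the $x_i$ and $y_j$. Put $v_{i,j}=(x_i,y_j)$.

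For given $(i,j)$, each orbit contains exactly one pair with $v_{i,j}=o$. We obtain a probability measure on $\Omega$ by taking $x$ and $y$ independent and uniformly distributed subject to $v_{i,j}=o$. On any rectangle of indices containing $(i,j)$, this gives the uniform measure on the finite set of orbits of pairs of geodesic segments. Hence the measure does not depend on $(i,j)$, and it is invariant under both shifts and under reversing $x$ or $y$. We write $\E$ for the integral.

\begin{lem}\label{mixing}
There is $\lambda_0\in(0,1)$ with the following property. Let $d\geq1$ and let $f,g:\Omega\to[-1,1]$. If $f$ depends only on $(x_i)_{i\leq0}$ and $y$, and $g$ depends only on $(x_i)_{i\geq d}$ and $y$, then
\[ |\E(fg)-\E(f)\E(g)|\leq C\lambda_0^d. \]
The same holds with the roles of $x$ and $y$ exchanged.
\end{lem}
\begin{proof}
After a shift, we may suppose that $y$ enters only through $y_0,\dots,y_n$. Let $\mathcal V$ be the set of orbits of $(x_0;y_0,\dots,y_n)$ and let $\mathcal E$ be the set of orbits of $(x_0,x_1;y_0,\dots,y_n)$, both with the uniform probability measure. We suppress the $y_j$ from the notation. The normalization $v_{0,0}=o$ identifies $\mathcal V$ with $S_n(Y)$, and averaging over the neighbours of $x_0$ becomes the operator $M=(p+1)^{-1}\sum_{a\in A}a$. Define a doubly stochastic operator $P$ on $L^2(\mathcal E)$ by
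\[ (Ph)(x_0,x_1)=\frac1p\sum_{x_2\sim x_1,\ x_2\neq x_0}h(x_1,x_2). \]
Let $\tilde f(x_0,x_1)$ be the average of $f$ over $(x_i)_{i<0}$, and let $\tilde g(x_{d-1},x_d)$ be the average of $g$ over $(x_i)_{i>d}$. Then $\E(fg)=\langle P^{d-1}\tilde g,\tilde f\rangle$. So we have to estimate the powers of $P$ on the functions of mean zero.

Choose an orthonormal basis of eigenvectors of $M$ containing the constant function. For a basis vector $u$ with eigenvalue $r$, let $W_u\subset L^2(\mathcal E)$ be the span of $u(x_0)$ and $u(x_1)$. These spaces are mutually orthogonal. The operator $P$ sends $u(x_0)$ to $u(x_1)$, and sends $u(x_1)$ to $p^{-1}((p+1)ru(x_1)-u(x_0))$. Thus $W_u$ is invariant, and the eigenvalues of $P$ on it are roots of
\[ p\tau^2-(p+1)r\tau+1=0. \]
If $u$ is not constant, then $|r|\leq\mu$. A non-real root has modulus $p^{-1/2}$, and a real root satisfies $p|\tau|+|\tau|^{-1}\leq(p+1)\mu$. So the roots have modulus at most some $\lambda_1\in(0,1)$ depending only on $p$ and $\mu$. Putting the contraction $P|W_u$ in triangular form, we get $\|P^m|W_u\|\leq\lambda_1^m+m\lambda_1^{m-1}$.

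If $h$ is orthogonal to all $W_u$, then its sums over either variable vanish, and $(Ph)(x_0,x_1)=-p^{-1}h(x_1,x_0)$. These functions therefore form an invariant subspace on which $\|P\|\leq1/p$. None of the bounds depends on $n$, and the assertion follows. The vertical case is symmetric.
\end{proof}

\begin{lem}\label{box}
Let $x,y$ be independent random variables and let $x',y'$ be further independent copies of them. If $F(x,y)$ is bounded and real, and $\alpha(x),\beta(y)$ lie in the unit ball of a Hilbert space, then
\[ \bigl|\E\bigl(F(x,y)\langle\beta(y),\alpha(x)\rangle\bigr)\bigr|^4
\leq\E\bigl(F(x,y)F(x,y')F(x',y)F(x',y')\bigr). \]
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality, $|\E(F\langle\beta,\alpha\rangle)|^2$ is at most
\[ \E_x\|\E_yF(x,y)\beta(y)\|^2
=\E_{y,y'}\bigl(\langle\beta(y),\beta(y')\rangle\,\E_xF(x,y)F(x,y')\bigr). \]
The square of this is at most $\E_{y,y'}(\E_xF(x,y)F(x,y'))^2$, which is the right-hand side.
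\end{proof}

For $n\geq0$, let $\mathcal F_n$ be the space of real functions on $\Omega$ which depend only on the $x_i$ and $y_j$ with $-n\leq i,j\leq n+1$. In the next theorem, $\alpha$ lives on the bottom row of a large square, $\beta$ on its right column, and $F$ in its middle.

\begin{thm}\label{corner}
There is $\lambda\in(0,1)$ with the following property. Let $N>n\geq0$ and let $F\in\mathcal F_n$ satisfy $\E(F)=0$. Let $\alpha,\beta$ be functions from $\Omega$ to a Hilbert space. Suppose that $\alpha$ depends only on $x$ and $y_{-N},y_{-N+1}$, and that $\beta$ depends only on $x_N,x_{N+1}$ and $y$. Then
\[ |\E(F\langle\beta,\alpha\rangle)|
\leq C\lambda^{N-n}\|F\|_\infty\|\alpha\|_\infty\|\beta\|_\infty. \]
\end{thm}
\begin{proof}
We may suppose that the three norms are at most one. Normalize $v_{N+1,-N}=o$ and condition on $x_N$ and $y_{-N+1}$. Then $x$ and $y$ are independent, $\alpha$ is a function of $x$, and $\beta$ is a function of $y$. Lemma \ref{box} and Jensen's inequality give
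\begin{equation}\label{four}
|\E(F\langle\beta,\alpha\rangle)|^4\leq\E\bigl(F(x,y)F(x,y')F(x',y)F(x',y')\bigr).
\end{equation}
Here $x$ and $x'$ are independent continuations of the edge $(x_N,x_{N+1})$, and $y$ and $y'$ are independent continuations of $(y_{-N},y_{-N+1})$.

Let $i,j\geq0$ be the largest integers with $x_{N-i}=x'_{N-i}$ and $y_{-N+1+j}=y'_{-N+1+j}$. Put $L=N-n-1$. The events $i\geq L/2$ and $j\geq L/2$ each have probability at most $2^{-L/2}$. Condition now on values $i,j<L/2$. Then
\[ (x_{-n},\dots,x_{N-i},\dots,x'_{-n})\quad\text{and}\quad
(y_{n+1},\dots,y_{-N+1+j},\dots,y'_{n+1}) \]
are geodesic segments, and the orbit of this pair is uniformly distributed. Indeed, together with the stems which join their midpoints to $o_X$ and $o_Y$, the segments form two independent uniformly distributed tripods of fixed shapes. By simple transitivity, this is the uniform distribution on the orbits of pairs of such tripods. Every pair of segments admits the same number of pairs of stems, so forgetting the stems preserves uniformity.

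We may therefore regard the four factors in \eqref{four} as functions on $\Omega$, located at the four corners of a rectangle. Each is obtained from $F$ by shifts and reversals, and so has mean zero. The horizontal gap between them is $2(L-i)>L$, and the vertical gap is $2(L-j)>L$. By the horizontal case of Lemma \ref{mixing}, the covariance of $F(x,y)F(x,y')$ and $F(x',y)F(x',y')$ has modulus at most $C\lambda_0^L$. By the vertical case, so does the mean of $F(x,y)F(x,y')$. Hence \eqref{four} is at most $2^{1-L/2}+C\lambda_0^L$, and we can take $\lambda=\max\{2^{-1/2},\lambda_0\}^{1/4}$.
\end{proof}

\section{Central extensions of lattices in products of trees}

We keep the notation of Section 2. The stabilizer of a cell of $X\times Y$ is finite, hence trivial. So $K=\Gamma\backslash(X\times Y)$ is a finite aspherical square complex, and $H^2(\Gamma,\Z)=H^2(K,\Z)$. Since $\Gamma$ acts properly on a product of trees, it has the Haagerup property \cite{CCJJV}. Our main result reads as follows.

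\begin{thm}\label{main}
Let $\Gamma$ be uniformly non-degenerate, and let
\[ 1\to\Z\to\tilde\Gamma\to\Gamma\to1 \]
be a central extension whose class in $H^2(\Gamma,\Z)$ has infinite order. Then $\tilde\Gamma$ has property (T) relative to $\Z$. In particular, $\tilde\Gamma$ does not have the Haagerup property.
\end{thm}

The condition on the class is necessary. If the class has finite order, then $\tilde\Gamma$ embeds in $\Gamma\times\Q$, which has the Haagerup property.

The proof occupies the rest of this section. A real $2$-cochain on $K$ is a $\Gamma$-invariant function $\theta(x_0,x_1;y_0,y_1)$ of two oriented edges which changes sign when either edge is reversed. The boundary of the corresponding square is the loop $v_{0,0},v_{1,0},v_{1,1},v_{0,1},v_{0,0}$. We call $\theta$ harmonic if it is orthogonal to the coboundaries, that is, if
\[ \sum_{x_1\sim x_0}\theta(x_0,x_1;y_0,y_1)=0,\qquad
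\sum_{y_1\sim y_0}\theta(x_0,x_1;y_0,y_1)=0. \]
Fix a non-zero harmonic $\theta$. From here on, $C$ and the constants in $O(\cdot)$ depend only on $\Gamma$ and $\theta$. We regard $\theta$ as an element of $\mathcal F_0$, and put
\[ \Theta_n=\sum_{i,j=-n}^n\theta(x_i,x_{i+1};y_j,y_{j+1})\in\mathcal F_n,
\qquad\kappa_n=\E(\theta\Theta_n). \]

\begin{lem}\label{kappa}
We have $\E(\theta)=0$ and $0<\E(\theta^2)\leq\kappa_n\leq9\E(\theta^2)$.
\end{lem}
\begin{proof}
The first assertion follows from harmonicity. Moreover, the average of $\theta(x_1,x_2;y_0,y_1)$ over the $p$ choices of $x_2$ is
\[ -p^{-1}\theta(x_1,x_0;y_0,y_1)=p^{-1}\theta(x_0,x_1;y_0,y_1). \]
The same computation applies to a backward step and to vertical steps. By iteration, $\kappa_n=\E(\theta^2)\sum_{i,j=-n}^np^{-|i|}q^{-|j|}$.
\end{proof}

Let $(U_s)_{s\in A\cup B}$ be unitaries on a Hilbert space $H$ with $U_{s^{-1}}=U_s^*$. We attach $U_s$ to each edge from $\gamma o$ to $\gamma so$. The transport along a path is the product, from left to right, of the unitaries on its edges. For $t\in\R$, we call $(U_s)$ a \emph{$t$-connection} if the transport around each square is the scalar $e^{\ii t\theta}$, with $\theta$ evaluated on that square.

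Fix a $t$-connection with $0<|t|<1$, and put $\eta=|t|^{1/4}$. For vertices $v,v'$, let $U(v,v')$ be the transport along the shortest path from $v$ to $v'$ which takes its horizontal steps first. This is a $\Gamma$-invariant function of $(v,v')$. In any path, exchanging a vertical step with the horizontal step after it multiplies the transport by a scalar $1+O(|t|)$, and deleting a backtrack has no effect. Therefore
\begin{equation}\label{paths}
\text{a path of length $l$ from $v$ to $v'$ has transport }U(v,v')+O(l^2|t|).
\end{equation}
In particular, the self-adjoint contractions
\[ M_1=\frac1{p+1}\sum_{a\in A}U_a,\qquad M_2=\frac1{q+1}\sum_{b\in B}U_b \]
satisfy $\|[M_1,M_2]\|\leq C|t|$, because $M_1M_2$ and $M_2M_1$ average the transports along the two halves of the boundaries of the squares at $o$.

\begin{lem}\label{eigen}
Suppose that some unit vector is moved by at most $\ep$ by every $U_s$. Then there is a unit vector $\xi$ such that the numbers $r_i=\langle M_i\xi,\xi\rangle$ satisfy
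\[ 1-2\ep-C\eta\leq r_i\leq1,\qquad\|M_i\xi-r_i\xi\|\leq C\eta\qquad(i=1,2). \]
\end{lem}
\begin{proof}
Put $S=M_1+M_2$ and $h=|t|^{1/2}$. The maximum $m$ of the spectrum of $S$ is at least $2-2\ep$. Take a unit vector $\xi_0$ with $\|(S-m)\xi_0\|\leq h$. We can cover $[-1,1]$ by at most $2/h$ intervals of length $2h$. One of them, with centre $r$, has mass at least $h/2$ for the spectral measure of $M_1$ at $\xi_0$. Let $D=h(M_1-r-\ii h)^{-1}$. Then
\[ \|D\|\leq1,\qquad\|D\xi_0\|^2\geq h/4,\qquad\|(M_1-r)D\|\leq h, \]
and $\|[S,D]\|\leq h^{-1}\|[M_1,M_2]\|\leq Ch$. So $\xi=D\xi_0/\|D\xi_0\|$ satisfies $\|(M_1-r)\xi\|\leq2\eta$ and $\|(S-m)\xi\|\leq C\eta$, whence $\|(M_2-m+r)\xi\|\leq C\eta$. Replacing $r$ and $m-r$ by $r_1$ and $r_2$ can only reduce the errors. Finally, $r_1+r_2\geq m-C\eta$ and $r_i\leq1$.
\end{proof}

Let $\xi$ be as in this lemma. Let $\rho_1$ and $\rho_2$ be the larger roots of
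\[ p\rho_1^2-(p+1)r_1\rho_1+1=0,\qquad q\rho_2^2-(q+1)r_2\rho_2+1=0. \]
For $r_i$ near one, $\rho_i$ is real and at most one, and it tends to one with $r_i$. We take $\ep$ and $|t|$ so small that $\rho_1,\rho_2\in[3/4,1]$. Put
\[ \sigma_1=(p\rho_1)^{-1},\qquad\sigma_2=(q\rho_2)^{-1},\qquad\rho=(\rho_1\rho_2)^2, \]
so that $0<\sigma_i\leq2/3$. Let $\iota:\Omega\to\Omega$ be the half-turn which replaces $x_i$ by $x_{1-i}$ and $y_j$ by $y_{1-j}$. It preserves the measure and the function $\theta$. For $n\geq0$, we define functions on $\Omega$ by
\begin{align*}
\zeta_n&=\sum_{i,j=0}^1(-\sigma_1)^i(-\sigma_2)^j\,U(v_{n+1,n+1},v_{n+1-i,n+1-j})\xi,\\
k_n&=\bigl\langle U(v_{-n,-n},v_{n+1,n+1})\zeta_n,\ \zeta_n\circ\iota\bigr\rangle.
\end{align*}
Note that $\|\zeta_n\|\leq4$ and $|k_n|\leq16$.

\begin{lem}\label{kernel}
The functions $k_n$ have the following properties.
\begin{enumerate}
\item $e^{-\ii t\Theta_n}k_n=\overline{k_n\circ\iota}$.
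\item If $N>n$, $F\in\mathcal F_n$ and $\E(F)=0$, then $|\E(Fk_N)|\leq C\lambda^{N-n}\|F\|_\infty$.
\item If $N>n$ and $F\in\mathcal F_n$, then $|\E(Fk_N)-\rho^{N-n}\E(Fk_n)|\leq CN^3\eta\|F\|_\infty$.
\item If $r_1$ and $r_2$ are close enough to one, in terms of $p$ and $q$ only, then $|\E(k_0)|\geq1/100$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $v=v_{-n,-n}$ and $v'=v_{n+1,n+1}$. The product $U(v,v')U(v',v)$ is the transport around the large square with these opposite corners. Since the transports around unit squares are scalars, it equals $e^{\ii t\Theta_n}$. Hence
\[ e^{-\ii t\Theta_n}k_n=\langle\zeta_n,U(v',v)(\zeta_n\circ\iota)\rangle=\overline{k_n\circ\iota}. \]

(2) We have $k_N=\langle\beta,\alpha\rangle$, where
\[ \alpha=U(v_{-N,-N},v_{N+1,-N})^*(\zeta_N\circ\iota),\qquad
\beta=U(v_{N+1,-N},v_{N+1,N+1})\zeta_N. \]
The function $\zeta_N$ involves only the coordinates with indices $N,N+1$, and $\zeta_N\circ\iota$ only those with indices $-N,-N+1$. So Theorem \ref{corner} applies.

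(3) Fix all $x_i,y_j$ with $-n\leq i,j\leq n+1$, and let $v,v'$ be as in (1). Put $g(w)=U(v',w)\xi$ for vertices $w$. If $w$ is within distance two of $v'$, then by \eqref{paths} the average of $g$ over the horizontal neighbours of $w$ is
\[ U(v',w)M_1\xi+O(|t|)=r_1g(w)+O(\eta). \]
We have $(p+1)r_1/p=\rho_1+\sigma_1$ and $\rho_1\sigma_1=1/p$. Thus, for $j=n+1,n+2$, the average of $g(v_{n+2,j})-\sigma_1g(v_{n+1,j})$ over the $p$ choices of $x_{n+2}$ is
\[ \rho_1\bigl(g(v_{n+1,j})-\sigma_1g(v_{n,j})\bigr)+O(\eta). \]
The analogous formula holds vertically. Now let $\nu=U(v',v_{n+2,n+2})\zeta_{n+1}$. By \eqref{paths},
\[ \nu=\sum_{i,j=0}^1(-\sigma_1)^i(-\sigma_2)^jg(v_{n+2-i,n+2-j})+O(|t|). \]
Averaging first over $x_{n+2}$ and then over $y_{n+2}$, we find that $\nu$ has conditional mean $\rho_1\rho_2\zeta_n+O(\eta)$. By symmetry, $\nu\circ\iota$ has conditional mean $\rho_1\rho_2\,\zeta_n\circ\iota+O(\eta)$. These two vectors are conditionally independent, since the second involves the new coordinates $x_{-n-1},y_{-n-1}$ only. Another application of \eqref{paths} gives
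\[ k_{n+1}=\langle U(v,v')\nu,\nu\circ\iota\rangle+O((n+1)^2|t|). \]
Hence the conditional mean of $k_{n+1}$ is $\rho k_n+O((n+1)^2\eta)$. Using this for $n,n+1,\dots,N-1$, and recalling $\rho\leq1$, we obtain (3).

(4) We have $\sum_{a\in A}\|U_a\xi-\xi\|^2=2(p+1)(1-r_1)$, and similarly for $B$. Every transport occurring in $k_0$ is a product of at most two of the $U_s$. So $k_0-(1-\sigma_1)^2(1-\sigma_2)^2$ tends to zero uniformly as $r_1,r_2\to1$, while $(1-\sigma_1)^2(1-\sigma_2)^2\geq1/81$.
\end{proof}

The point of the next lemma is that $\ep$ does not depend on $t$.

\begin{lem}\label{gap}
There are $\ep>0$ and $t_0>0$ such that, for every $t$-connection with $0<|t|<t_0$, no unit vector is moved by at most $\ep$ by every $U_s$.
\end{lem}
\begin{proof}
By Lemma \ref{eigen} and Lemma \ref{kernel} (4), we can fix $\ep>0$ and $t_1\in(0,1)$ so that, whenever $0<|t|<t_1$ and such a vector exists, the construction above applies and gives
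\[ \rho\geq\lambda^{1/32},\qquad|\E(k_0)|\geq1/100. \]
Suppose that we are in this situation. We will bound $|t|$ from below. Let $n\geq1$ be the integer with $\lambda^n\leq t^2<\lambda^{n-1}$.

Lemma \ref{kernel} (2), applied to $\theta\in\mathcal F_0$, gives $|\E(\theta k_n)|\leq Ct^2$. By Lemma \ref{kernel} (1) and the $\iota$-invariance of $\theta$, the number $\E(\theta e^{-\ii t\Theta_n}k_n)$ is the complex conjugate of $\E(\theta k_n)$. Subtracting, we get
\[ \bigl|\E\bigl(\theta(1-e^{-\ii t\Theta_n})k_n\bigr)\bigr|\leq Ct^2. \]
Since $|\Theta_n|\leq Cn^2$, we have $1-e^{-\ii t\Theta_n}=\ii t\Theta_n+O(n^4t^2)$. As $t\neq0$, we may divide by $t$ and obtain
\begin{equation}\label{first}
|\E(\theta\Theta_nk_n)|\leq Cn^4|t|.
\end{equation}

Next, the function $F=\theta\Theta_n-\kappa_n$ belongs to $\mathcal F_n$, has mean zero, and is bounded by $Cn^2$. Lemma \ref{kernel} (2) and (3) with $N=2n$ yield
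\begin{equation}\label{second}
\rho^n|\E(Fk_n)|\leq Cn^2\lambda^n+Cn^5\eta\leq Cn^5\eta.
\end{equation}
Because $\kappa_n\E(k_n)=\E(\theta\Theta_nk_n)-\E(Fk_n)$, it follows from \eqref{first}, \eqref{second} and Lemma \ref{kappa} that $\rho^n|\E(k_n)|\leq Cn^5\eta$.

On the other hand, Lemma \ref{kernel} (3) for the constant function in $\mathcal F_0$ gives $|\E(k_n)-\rho^n\E(k_0)|\leq Cn^3\eta$. Altogether,
\[ \frac{\lambda^{n/16}}{100}\leq\rho^{2n}|\E(k_0)|\leq Cn^5\eta\leq Cn^5\lambda^{(n-1)/8}. \]
This forces $n\leq n_0$ for some $n_0$ depending only on $\Gamma$ and $\theta$. Hence $|t|\geq\lambda^{n_0/2}$, and $t_0=\min\{t_1,\lambda^{n_0/2}\}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z$ generate the central subgroup $\Z$. As $\Gamma$ has no involutions, we can choose lifts $\tilde s\in\tilde\Gamma$ of the elements $s\in A\cup B$ so that inverse elements have inverse lifts. The product of the lifts around a square is a power of $z$. The exponents form an integral $2$-cochain $c$ on $K$, which represents the class of the extension up to sign. This class is non-zero in $H^2(K,\R)$. So $c=\theta+d\chi$, where $\theta$ is harmonic and non-zero, and $\chi$ is a real $1$-cochain, that is, a function on $A\cup B$ with $\chi(s^{-1})=-\chi(s)$. Take $\ep$ and $t_0$ from Lemma \ref{gap}, and choose $\delta>0$ with $2\delta<t_0$ and $\delta(1+2\|\chi\|_\infty)\leq\ep$. Let $Q$ consist of $z$ and the $\tilde s$.

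Let $\pi$ be a unitary representation of $\tilde\Gamma$ without non-zero $z$-fixed vectors. We claim that
\begin{equation}\label{kazhdan}
\sum_{g\in Q}\|\pi(g)\xi-\xi\|^2\geq\delta^2\|\xi\|^2
\end{equation}
for all $\xi$. Suppose first that $\pi(z)$ is a scalar $e^{\ii t}\neq1$, with $|t|$ chosen minimal. Then $U_s=e^{-\ii t\chi(s)}\pi(\tilde s)$ is a $t$-connection. If a unit vector $\xi$ violated \eqref{kazhdan}, we would have $0<|t|\leq2|e^{\ii t}-1|<t_0$ and $\|U_s\xi-\xi\|\leq\delta+2\delta\|\chi\|_\infty\leq\ep$, contrary to Lemma \ref{gap}.

In general, we may pass to the separable subrepresentation generated by $\xi$. Since $z$ is central, it is a direct integral of representations in which $z$ acts as a scalar, and almost all of these scalars differ from one. Integration gives \eqref{kazhdan}. Thus $\pi$ has no almost invariant vectors.
\end{proof}

\section{An example}

Let $p$ and $q$ be distinct primes congruent to $1$ modulo $4$. Consider the integral quaternions $a_0+a_1\mathbf i+a_2\mathbf j+a_3\mathbf k$ with $a_0$ odd and $a_1,a_2,a_3$ even, whose norm has the form $p^kq^l$. Their classes modulo rational scalars form a group $\Gamma_{p,q}$. The quaternions split over $\Z_p$ and $\Z_q$, so that $\Gamma_{p,q}$ embeds in $\PGL_2(\Q_p)\times\PGL_2(\Q_q)$. Let $X$ and $Y$ be the Bruhat--Tits trees of the two factors, with their standard base vertices. We quote three facts.
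\begin{itemize}
\item The group $\Gamma_{p,q}$ is torsion-free and acts simply transitively on the vertices of $X\times Y$. The sets $A$ and $B$ consist of the classes of the above quaternions of norm $p$ and $q$, respectively (\cite{Mo}, \cite[Section 2.4]{BM}).
\item Let $\Lambda$ be the stabilizer of $o_Y$, which is generated by $A$, and let $\Lambda_n$ be the kernel of $\Lambda\to\PGL_2(\Z/q^n\Z)$. Every eigenvalue of the adjacency operator of $\Lambda_n\backslash X$ other than $\pm(p+1)$ has modulus at most $2\sqrt p$. This is the Ramanujan bound for congruence quotients (\cite{LPS}, \cite[Chapter 7]{Lu}).
\item The quaternions over $\Z[1/p]$ which have norm one and are congruent to $1$ modulo $2$ are dense in $\SL_2(\Z_q)$. This is a case of the strong approximation theorem (see \cite[Chapters 6 and 7]{Lu}).
\end{itemize}

\begin{lem}
The group $\Gamma_{p,q}$ is uniformly non-degenerate.
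\end{lem}
\begin{proof}
The action of $\Lambda$ on $S_n(Y)$ factors through $\Lambda/\Lambda_n$, whose Cayley graph is $\Lambda_n\backslash X$. So an eigenvalue of $(p+1)^{-1}\sum_{a\in A}a$ on $\ell^2(S_n(Y))$ is either $\pm1$ or of modulus at most $2\sqrt p/(p+1)<1$. An eigenvector for $\pm1$ is fixed by all words of even length in $A$. The quaternions in the third fact define elements of $\Lambda$ which move $o_X$ by an even distance, and so they are such words. Since $\SL_2(\Z_q)$ is transitive on $S_n(Y)$, the eigenvector is constant. The same argument applies with $p$ and $q$ exchanged.
\end{proof}

Take $p=5$ and $q=13$. The complex $K$ has one vertex, $3+7$ edges and $21$ squares, and gives a presentation of $\Gamma_{5,13}$ with ten generators and $21$ relators of length four. The generators $a=1+2\mathbf i$ and $b=3+2\mathbf i$ commute. So one of the relators is $aba^{-1}b^{-1}$, and its square is a $2$-cycle in $K$. The cochain which equals one on this square and zero on the other twenty pairs non-trivially with that cycle. Hence its class has infinite order.

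The corresponding extension $\tilde\Gamma$ is obtained by adding a central generator $z$, replacing the relation $aba^{-1}b^{-1}=1$ by $aba^{-1}b^{-1}=z$, and keeping the other twenty relations. It is the fundamental group of a circle bundle over $K$. Theorem \ref{main} now answers the question of Section 1.

\begin{thm}
The group $\tilde\Gamma$ is finitely presented and torsion-free, and it has property (T) relative to the infinite central subgroup $\langle z\rangle$. Thus $\tilde\Gamma/\langle z\rangle=\Gamma_{5,13}$ has the Haagerup property, but $\tilde\Gamma$ does not.
\end{thm}

\section{Lattices in products of Lie groups}

For ordinary representations, the horizontal and vertical averages commute, and the comparison of the two directions has no error term. We carry this out for Lie groups.

Let $G_1$ and $G_2$ be non-trivial connected semisimple Lie groups with finite centre and without compact factors. Let $\Gamma$ now be an irreducible cocompact lattice in $G=G_1\times G_2$. We give $W=\Gamma\backslash G$ its invariant probability measure, and write $|g|$ for the distance by which $g$ moves a base point of the symmetric space of $G$.

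No simple factor of $G$ has almost invariant vectors in $L^2_0(W)$ (see \cite{KS}). Therefore the theorem of Bj\"orklund, Einsiedler and Gorodnik \cite[Theorem 1.1]{BEG} applies. It gives $\delta>0$ such that, for every real $f\in C^\infty(W)$ of mean zero, there is a constant $C_f$ with
\begin{equation}\label{BEG}
\Bigl|\int_W\prod_{i=1}^4f(wh_i)\,dw\Bigr|
\leq C_f\exp\Bigl(-\delta\min_{i\neq j}|h_i^{-1}h_j|\Bigr)
\end{equation}
for all $h_1,\dots,h_4\in G$. This takes the place of Lemma \ref{mixing}.

\begin{thm}\label{Lie}
There are a finite set $Q\subset\Gamma$ and $\ep>0$ with the following property. If a unitary representation $\pi$ of $\Gamma$ has a unit vector which is moved by at most $\ep$ by every element of $Q$, then some non-zero subrepresentation of $\pi$ extends to a continuous unitary representation of $G$.
\end{thm}
\begin{proof}
Let $\mu_i$ be a symmetric probability measure on $G_i$ with a continuous compactly supported density. Let $a,a'$ have law $\mu_1^{*n}$ and let $b,b'$ have law $\mu_2^{*n}$, all four being independent. Since $G_i$ is not amenable, convolution by $\mu_i$ has norm less than one on $L^2(G_i)$ \cite[Appendix G]{BHV}. So the supremum of the density of $\mu_i^{*2n}$, which is at most $\|\mu_i^{*n}\|_2^2$, decays exponentially. As the volume of balls grows at most exponentially, the means of $e^{-\delta|a^{-1}a'|}$ and $e^{-\delta|b^{-1}b'|}$ also decay exponentially. By \eqref{BEG}, there is $\lambda\in(0,1)$, independent of $f$, such that
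\begin{equation}\label{Liebox}
\E\int_Wf(wab)f(wab')f(wa'b)f(wa'b')\,dw\leq C_f'\lambda^{4n}.
\end{equation}
Fix $r\in(\sqrt\lambda,1)$ and put $\ep=(1-r)/3$.

We may assume that the space $H$ of $\pi$ is separable. Let $\mathcal H$ be the Hilbert space of measurable maps $\xi:G\to H$ with $\xi(\gamma g)=\pi(\gamma)\xi(g)$ whose norm is square integrable on $W$. The group $G$ acts on $\mathcal H$ by right translation. Averaging over $\mu_1$ and $\mu_2$ gives commuting self-adjoint contractions $M_1$ and $M_2$. Let $\Pi_i$ be the spectral projection of $M_i$ for $[r,1]$, and put $\mathcal H_0=\Pi_1\Pi_2\mathcal H$.

Let $D\subset G$ be a relatively compact Borel fundamental domain, and let $Q$ be the finite set of $\gamma$ for which $\gamma D$ meets $D\cdot\operatorname{supp}\mu_1$ or $D\cdot\operatorname{supp}\mu_2$. Given a unit vector as in the statement, let $\xi_0\in\mathcal H$ be equal to this vector on $D$. Then $\|M_i\xi_0-\xi_0\|\leq\ep$, and so $\|(1-\Pi_i)\xi_0\|\leq1/3$. Hence $\mathcal H_0\neq0$.

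The operator $M_1M_2$ is convolution by a continuous compactly supported function on $G$. Since $W$ is compact, it maps $\mathcal H$ boundedly into the continuous maps with the supremum norm. On $\mathcal H_0$, each $M_i$ has an inverse of norm at most $1/r$. So every $\xi\in\mathcal H_0$ is continuous, and $\|\xi\|_\infty\leq C\|\xi\|$ with $C$ independent of $\xi$.

Take unit vectors $\xi,\zeta\in\mathcal H_0$ and elements $g_1\in G_1$, $g_2\in G_2$. Put $\zeta_n=g_1M_2^{-n}\zeta$ and $\xi_n=g_2M_1^{-n}\xi$. Their supremum norms are at most $Cr^{-n}$, and we have $g_1\zeta=M_2^n\zeta_n$ and $g_2\xi=M_1^n\xi_n$. For $f$ as above,
\begin{align*}
\int_Wf(w)\langle\zeta(wg_1),\xi(wg_2)\rangle\,dw
&=\E\int_Wf(w)\langle\zeta_n(wb^{-1}),\xi_n(wa^{-1})\rangle\,dw\\
&=\int_W\E\bigl(f(wab)\langle\zeta_n(wa),\xi_n(wb)\rangle\bigr)\,dw.
\end{align*}
In the second step we replaced $w$ by $wab$. Apply Lemma \ref{box} for each $w\in D$, and then Jensen's inequality and \eqref{Liebox}. The last integral is thus bounded by a constant times $(\lambda/r^2)^n$. Letting $n\to\infty$, we see that the left-hand side is zero. As $f$ was arbitrary, the continuous function $w\mapsto\langle\zeta(wg_1),\xi(wg_2)\rangle$ is constant.

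For any $g,g'\in G$, the function $w\mapsto\langle\zeta(wg),\xi(wg')\rangle$ is a right translate of a function of this kind, so it is constant too. Consequently, evaluation at the identity is isometric on the linear span of $G\mathcal H_0$. It intertwines the action of $\Gamma$ with $\pi$, because $\xi(\gamma)=\pi(\gamma)\xi(e)$. It therefore extends to a $\Gamma$-equivariant isometry from a non-zero closed $G$-invariant subspace of $\mathcal H$ into $H$, whose range is the required subrepresentation.
\end{proof}

Every finite dimensional continuous unitary representation of $G$ is trivial. So Theorem \ref{Lie} shows that a finite dimensional unitary representation of $\Gamma$ without non-zero fixed vectors has no unit vector moved by at most $\ep$ by all of $Q$. Applying this to the functions of mean zero on $\Gamma/\Lambda$, for all subgroups $\Lambda$ of finite index, we conclude that $\Gamma$ has property $(\tau)$.

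\begin{thebibliography}{CCJJV}
\bibitem[BHV]{BHV}Bekka, B.; de la Harpe, P.; Valette, A.;
\textit{Kazhdan's property (T)},
New Mathematical Monographs 11, Cambridge University Press, 2008.
\bibitem[BEG]{BEG}Bj\"orklund, M.; Einsiedler, M.; Gorodnik, A.;
\textit{Quantitative multiple mixing},
J. Eur. Math. Soc. 22 (2020), 1475--1529.
\bibitem[BM]{BM}Burger, M.; Mozes, S.;
\textit{Lattices in product of trees},
Publ. Math. Inst. Hautes \'Etudes Sci. 92 (2000), 151--194.
\bibitem[CCJJV]{CCJJV}Cherix, P.-A.; Cowling, M.; Jolissaint, P.; Julg, P.; Valette, A.;
\textit{Groups with the Haagerup property},
Progress in Mathematics 197, Birkh\"auser, 2001.
\bibitem[CGW]{CGW}Chung, F. R. K.; Graham, R. L.; Wilson, R. M.;
\textit{Quasi-random graphs},
Combinatorica 9 (1989), 345--362.
\bibitem[C]{C}Clozel, L.;
\textit{D\'emonstration de la conjecture $\tau$},
Invent. Math. 151 (2003), 297--328.
\bibitem[DV]{DV}Dogon, A.; Vigdorovich, I.;
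\textit{Hyperlinearity, stability and asymptotic spectral gap of higher rank lattices},
preprint, 2025.
\bibitem[I]{I}Ioana, A.;
\textit{Failure of the local lifting property for $C^*(\mathbb F_2\times\mathbb F_2)$},
preprint. arXiv:2611.36797.
\bibitem[KS]{KS}Kelmer, D.; Sarnak, P.;
\textit{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$},
J. Eur. Math. Soc. 11 (2009), 283--313.
\bibitem[La]{La}Lafforgue, V.;
\textit{Un renforcement de la propri\'et\'e (T)},
Duke Math. J. 143 (2008), 559--602.
\bibitem[Lu]{Lu}Lubotzky, A.;
\textit{Discrete groups, expanding graphs and invariant measures},
Progress in Mathematics 125, Birkh\"auser, 1994.
\bibitem[LPS]{LPS}Lubotzky, A.; Phillips, R.; Sarnak, P.;
\textit{Ramanujan graphs},
Combinatorica 8 (1988), 261--277.
\bibitem[LZ]{LZ}Lubotzky, A.; Zimmer, R. J.;
\textit{Variants of Kazhdan's property for subgroups of semisimple groups},
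Israel J. Math. 66 (1989), 289--299.
\bibitem[MY]{MY}Ma, Y.;
\textit{Failure of the local lifting property for the product of two free groups},
preprint. arXiv:2612.03988.
\bibitem[Ma]{Ma}Matui, H.;
\textit{Torsion in coinvariants of certain Cantor minimal $\Z^2$-systems},
Trans. Amer. Math. Soc. 360 (2008), 4913--4928.
\bibitem[Mo]{Mo}Mozes, S.;
\textit{Actions of Cartan subgroups},
Israel J. Math. 90 (1995), 253--294.
\bibitem[NPS]{NPS}Nicoara, R.; Popa, S.; Sasyk, R.;
\textit{On $\mathrm{II}_1$ factors arising from 2-cocycles of w-rigid groups},
J. Funct. Anal. 242 (2007), 230--246.
\bibitem[R]{R}Roydor, J.;
\textit{$C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property},
preprint. arXiv:2611.31147.
\bibitem[S]{S}Shalom, Y.;
\textit{Rigidity of commensurators and irreducible lattices},
Invent. Math. 141 (2000), 1--54.
\end{thebibliography}
\end{document}
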